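# The singular set of an area-minimizing integral current can have full Minkowski dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** *For every $m\ge3$ and every codimension at least $3$, we construct an $m$-dimensional area-minimizing integral current in a smooth Riemannian metric whose singular set has Minkowski dimension $m$. This happens in every neighborhood of a flat singular point of density $4$, although the Hausdorff dimension is at most $m-2$ by Almgren's theorem. At a flat point of density $Q$, the mass of the $r$-neighborhood of the singular set can decay more slowly than the reciprocal of a $(Q-4)$-times iterated logarithm of $1/r$. Hence Almgren's theorem has no effective form with a power rate, or with any fixed iterated logarithmic rate.*

## 1. Introduction

Let $T$ be an $m$-dimensional integral current in a smooth Riemannian manifold of dimension $m+\bar n$. Assume that $T$ minimizes area in some open set and has no boundary there. We denote by $\mathrm{Sing}(T)$ the set of points of its support near which $T$ is not a multiple of an embedded submanifold. We write $\mathbf B_r(E)$ for the $r$-neighborhood of a set $E$.

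In codimension one, Federer's dimension bound [Fe] has an effective form. By Cheeger–Naber [CN] and Naber–Valtorta [NV], the mass of $T$ in $\mathbf B_r(\mathrm{Sing}(T))$ is locally $O(r^7)$. In higher codimension, Almgren [Al] proved that $\mathrm{Sing}(T)$ has Hausdorff dimension at most $m-2$; see also [DLS]. For $m=2$ it is discrete [Ch, DSS]. In general it is $(m-2)$-rectifiable, by De Lellis–Minter–Skorobogatova [DS1, DS2, DMS] and independently by Krummel–Wickramasekera [KW1, KW2].

The next question, raised in [DS1] and [CS], is how large the singular set is in a quantitative sense. By analogy with codimension one, one would expect $\mathbf B_r(\mathrm{Sing}(T))$ to have mass $O(r^2)$, or at least $O(r^\alpha)$ for some $\alpha>0$ depending on $T$. We show that even much weaker bounds fail. Let $\log^{(k)}$ denote the $k$-fold iterated logarithm.

**Theorem 1.1.** *Let $m\ge3$, $\bar n\ge3$ and $Q\ge4$ be integers. There are a complete smooth metric on $\mathbb R^{m+\bar n}$, a ball $\mathbf B$ centered at $0$, and an $m$-dimensional integral current $T$ with the following properties.*

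1. *In $\mathbf B$, the current $T$ has no boundary and is calibrated by a smooth closed form. In particular it is area-minimizing.*
2. *The unique tangent cone to $T$ at $0$ is a plane with multiplicity $Q$.*
3. *For every neighborhood $U$ of $0$ and all sufficiently small $r$,*
$$\|T\|\big(\mathbf B_r(\mathrm{Sing}(T)\cap U)\big)\ \ge\ \exp\Big(-\big(\log^{(Q-2)}\tfrac1r\big)^2\Big).\tag{1.1}$$

*When $m=\bar n=3$, $T$ is Lagrangian for the standard symplectic form and is smoothly immersed away from $0$.*

**Corollary 1.2.** *The lower and upper Minkowski dimensions of $\mathrm{Sing}(T)\cap U$ equal $m$ for every neighborhood $U\Subset\mathbf B$ of $0$. If $Q\ge5$, the left side of (1.1) is at least $1/\log^{(Q-4)}(1/r)$ for small $r$.*

Indeed, the right side of (1.1) is $r^{o(1)}$. By the monotonicity formula, balls of radius $r$ centered on the support have mass comparable to $r^m$. For the second claim, use $e^t\ge t^2$ for $t\geq 0$.

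### 1.1. Flat singularities and density

The known quantitative results treat one density at a time. Skorobogatova [Sk] proved that the singular points of density at least $q\in\mathbb N$ have upper Minkowski dimension at most $m-2$, away from the singular points of density at least $q+1$. Caldini–Skorobogatova [CS] proved that the flat singular points of locally highest density have finite $\mathcal H^{m-2}$ measure. In Euclidean space, [KW3] splits the singular set locally into finitely many locally compact sets, each of locally finite measure.

The bound of [Sk] is sometimes quoted for the whole singular set. Theorem 1.1 shows that its restriction on the density cannot be removed. The points responsible for (1.1) have density $2$ and accumulate at a flat point of density $Q$. This is the phenomenon that [CS] singles out as the main obstruction to global bounds.

### 1.2. The mechanism

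Our currents consist of a plane and $Q-1$ further sheets, each much closer to the plane than the previous one.

**Example 1.3.** Let $P$ be a polynomial in $\zeta=x_1+ix_2$ whose derivative vanishes on a fine grid. The graph of $\eta\nabla\operatorname{Re}P$ in $\mathbb R^3\times\mathbb R^3$ is special Lagrangian. It crosses $\mathbb R^3\times\{0\}$ along a dense array of parallel lines, however small $\eta$ is.

To use ever finer arrays near a point, we need a sheet whose distance from the plane has unbounded frequency there. Unique continuation forbids this for a smooth sheet. But where a second sheet, the *carrier*, crosses the plane transversally, we can join the two by a Lawlor neck. The neck acts on the first sheet as a point charge, and we are free to choose its strength.

A suitable system of charges, which we call a *wall*, produces a field that is large on a sphere and negligible on both sides of it. Across a wall we can replace the sheet by a much lower one, doubling the logarithm of its inverse height. A carrier with many crossing lines supports polynomially many walls in a thin shell. The new sheet can therefore be given exponentially more crossing lines than its carrier, and it then serves as the carrier for the next sheet. Each sheet adds one logarithm to (1.1).

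### 1.3. Comparison with earlier constructions

Simon [Si] and Liu [L1, L2] used the freedom in a smooth metric to produce fractal singular sets. Those sets lie in submanifolds of codimension at least two in the current, so they satisfy the expected Minkowski bounds. From [L1] we borrow the idea of pushing one sheet off another along their intersection.

The necks are Lawlor's [La]. They were first glued into special Lagrangians in [Bu, Le, Jo]. We prove the version that we need, because our angles degenerate. Cutting off a solution where another one dominates is the classical device behind counterexamples to unique continuation [Pl]. Our calibrations are closed primitive stable forms, as in [Hi, FPPZ].

Our metrics are not real analytic. We prove nothing about Euclidean ambient spaces or about codimension two. We also do not know whether some iterated logarithmic bound, with the number of iterations depending on the density, always holds.

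## 2. Main statements

Except at the end of Section 2.3, we work with $m=3$ in $\mathbb C^3$. The coordinates are $z=x+iy$, the symplectic form is $\omega_0=\sum dx_k\wedge dy_k$, and $\mathbb R^3=\{y=0\}$. We write $\Gamma(h)=\{x+i\nabla h(x)\}$.

Most objects come in sequences. We usually omit the index, and all statements are meant for large values of it. Given a parameter $\Lambda\to\infty$ and a positive number or function $A$, we write
$$F\prec_\Lambda A\quad\text{if}\quad |D^kF|\le e^{o(\Lambda)}A\ \text{ for every fixed }k\ge0 .$$
The term $o(\Lambda)$ may depend on $k$ but not on the point. We fix a smooth cut-off $\chi$ which equals $1$ on $[-\frac14,\frac14]$ and is supported in $(-\frac12,\frac12)$.

### 2.1. Calibrations generated by a potential

Let $K(x,y)$ be a smooth function with small Hessian. Let $\sigma_2$ denote the sum of the principal $2\times2$ minors, and put
$$C=D_y^2K,\quad c=\sum_k\partial_{x_k}\partial_{y_k}K,\quad B=\tfrac12(\operatorname{tr}C)I-C,\quad \mu^2=1+c+\sigma_2(B).$$
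With $\beta=dy-B\,dx$, define
$$\Omega_K=\mu^2\bigwedge_{k=1}^3\Big(dx_k+\frac i\mu\beta_k\Big),\qquad g_K=\mu^{4/3}\sum_{k=1}^3\Big(dx_k^2+\frac{\beta_k^2}{\mu^2}\Big).$$
These are the Euclidean structures $\Omega_0,g_0$ wherever $D^2K=0$.

**Lemma 2.1.** *$\operatorname{Re}\Omega_K$ is a calibration for $g_K$. It calibrates, with one of its orientations, each plane on which $\omega_0$ and $\operatorname{Im}\Omega_K$ vanish.*

*Proof.* In the coframe $\mu^{2/3}(dx_k+i\beta_k/\mu)$, the pair $(\Omega_K,g_K)$ is the standard one. Since $B$ is symmetric, its Kähler form is $\mu^{1/3}\omega_0$. The pointwise claims therefore follow from [HL].

On a plane $dy=H\,dx$, with $H$ any matrix, $\operatorname{Re}\Omega_K$ restricts to $dx_1\wedge dx_2\wedge dx_3$ times
$$\mu^2-\sigma_2(H-B)=1-\sigma_2(H)+\operatorname{tr}(CH)+c .$$
Hence $\operatorname{Re}\Omega_K=\operatorname{Re}\Omega_0+d\big(\sum_k\partial_{y_k}K\,{*dx_k}\big)$, where $*$ is the Hodge star of $\mathbb R^3$. This form is closed. ∎

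A Lagrangian on which $\operatorname{Im}\Omega_K$ vanishes will be called *$K$-special*. We always orient it by $\operatorname{Re}\Omega_K$. The graph $\Gamma(h)$ is $K$-special if and only if
$$\mathcal S_K[h]:=\mu^2\operatorname{tr}(D^2h-B)-\det(D^2h-B)=0,\tag{2.1}$$
with $\mu$ and $B$ evaluated at $(x,\nabla h(x))$. In particular $\mathcal S_0[h]=\Delta h-\det D^2h$.

**Definition 2.2.** A *configuration of multiplicity $Q$* is a pair $(K,L)$ in a ball $\mathbf B$ centered at $0$ such that:

- $K$ is smooth, vanishes to infinite order at $0$, and is $O(|y|^3)$;
- $L$ is a properly immersed $K$-special Lagrangian in $\mathbf B\setminus\{0\}$, and $\mathbb R^3$ is one of its components;
- $L\cap\mathbf B_r$ has area $O(r^3)$, and the blow-ups of $\llbracket L\rrbracket$ at $0$ converge to $Q\llbracket\mathbb R^3\rrbracket$.

We shrink $\mathbf B$ whenever convenient. The area bound and a radial cut-off show that $\llbracket L\rrbracket$ has no boundary in $\mathbf B$. It is thus calibrated and area-minimizing for $g_K$.

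### 2.2. Sites

A *shell* is a region of $\mathbb R^3$ between two spheres centered at $0$. A function $h\prec_\Lambda1$ on a shell is *$\Lambda$-regular* if there are finitely many lines, at mutual distance at least $e^{-o(\Lambda)}$ within the shell, such that:

- $\nabla h=0$ on the lines;
- on each line, the restriction of $D^2h$ to the normal plane has determinant at most $-e^{-o(\Lambda)}$;
- $|\nabla h|\ge e^{-o(\Lambda)}\operatorname{dist}(\cdot,\text{lines})$.

**Definition 2.3.** A *system of sites* for $(K,L)$ is a sequence of closed shells $Z=Z_j$, contained in disjoint open shells $Z^+$ that shrink to $0$. Each site has a parameter $N=N_j\to\infty$, a height $\kappa$, and a function $h$ on $Z^+$, called the *carrier*. We require the following.

(a) The height $\kappa$, the inner radius of $Z^+$ and $\operatorname{dist}(Z,\partial Z^+)$ are at least $e^{-o(N)}$.

(b) In $Z^+\times\{|y|\le\kappa\}$ we have $K=0$, and $L$ consists of $\mathbb R^3$ and $\Gamma(h)$.

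(c) The carrier is $N$-regular, $|\nabla h|\le\kappa/10$, and $\sup(|\nabla h|+|D^2h|)\to0$.

(d) One of the following two descriptions holds for all $j$.

*Axial sites.* Here $N=j^2$, $R_j=(j!)^{-10}$ and $Z=\{j^{-5}R_j\le|x|\le jR_j\}$. The lines are the coordinate axes. We mark the two spheres of radii $R_j$ and $j^{-4}R_j$. The *zone* of a marked sphere of radius $s$ is $\{s/j\le|x|\le js\}$.

*Lattice sites.* Here $2N_{j-1}\le N_j\le16N_{j-1}$ and $Z=\{R\le|x|\le(1+t)R\}$, with $N^{-1/40}\le t\le1$. The lines are parallel to the $x_3$-axis and pass through the points of $\delta\mathbb Z^2$ of norm at most $10R$, where $\delta=N^{-1/10}R$. We cut $Z$ into $\lfloor tN^{1/20}\rfloor$ shells of equal width and mark the middle sphere of each. Its *zone* is the middle half of that shell.

Number all marked spheres from the outside as $\Sigma_l$, and put $\lambda_l=2^l$. If $\Sigma_l$ lies in a site with parameter $N$, then
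$$l=o(N),\qquad N^2\le\lambda_l .\tag{2.2}$$
For axial sites this holds because $l=2j+O(1)$. For lattice sites, counting the spheres in the earlier sites gives
$$N^{1/50}\le l\le CN^{1/20}.\tag{2.3}$$

Suppose that $\Sigma_l$ and $\Sigma_{l+1}$ lie in the same site. We call the shell between their zones a *gap*, and we choose shells $Z'_l\subset Z_l'^+$ in it as follows.

- In the lattice case, they are the middle third and the middle half of the gap.
- In the axial case, they are $\{R'\le|x|\le2R'\}$ and $\{R'/2<|x|<4R'\}$, with $R'=j^{-2}R_j$.

### 2.3. The inductive statement

**Proposition 2.4.** *Suppose that a configuration of multiplicity $Q$ has a system of sites. Then there is a configuration of multiplicity $Q+1$ for which all but finitely many of the shells $Z'_l$ form a system of lattice sites, with parameters $N'_l=\lambda_l^2$.*

The numerical requirements in (d) for the new sites follow from (2.2). The rest is proved in Section 6.

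*Proof of Theorem 1.1.* By the Cauchy–Kovalevskaya theorem, $\mathcal S_0[h]=0$ has an analytic solution near $0$ with $h=0$ and $\partial_3h=x_1x_2$ on $\{x_3=0\}$. By uniqueness, $h$ is odd in each variable. So $h=x_1x_2x_3\,G$ with $G$ analytic and $G(0)=1$, and
$$|\nabla h|\ge c|x|\operatorname{dist}(x,\text{axes}).$$
On the axes, the normal Hessian has determinant $-(1+o(1))|x|^2$. Thus $K=0$ and $L=\mathbb R^3\cup\Gamma(h)$ form a configuration of multiplicity $2$ with a system of axial sites.

Apply Proposition 2.4 $k=Q-2$ times, and let $T=\llbracket L\rrbracket$ for the final configuration. Let $E_i(j)$ be the least parameter of a site produced at step $i$ inside the $j$-th axial site. Then $E_1(j)\ge e^j$, and (2.3) gives $\log E_{i+1}\ge E_i^{1/50}$. Hence
$$\log^{(k)}\big(E_k(j)^{1/10}\big)\ge c_kj .$$

The new sites inside a lattice site fill a fixed fraction of its volume. So the final sites inside the $j$-th axial site have total volume at least
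$$c_k(j^{-2}R_j)^3\ge e^{-Cj\log j}.$$
In each final site, $\mathbb R^3$ and the carrier cross along the lattice lines with different tangent planes. These lines therefore consist of singular points of $T$. At least half of the volume just counted lies within distance $E_k(j)^{-1/10}$ of them.

Given a small $r$, take $j=\lceil c_k^{-1}\log^{(k)}(1/r)\rceil$. The $j$-th axial site then lies in $U$, and the left side of (1.1) is at least $e^{-Cj\log j}$. This proves (1.1), with room for any constant factor. Cutting off $K$ outside a small ball makes the metric complete.

In general dimensions, use $T\times\llbracket\mathbb R^{m-3}\rrbracket\times\llbracket0\rrbracket$ in the Riemannian product $\mathbb C^3\times\mathbb R^{m-3}\times\mathbb R^{\bar n-3}$. It is calibrated by the wedge product of $\operatorname{Re}\Omega_K$ with the volume form of $\mathbb R^{m-3}$ [HL]. ∎

**Remark 2.5.** The lines just counted have total length at least $e^{-Cj\log j}E_k(j)^{1/5}$, which tends to infinity. So these singular sets also have locally infinite $\mathcal H^{m-2}$ measure.

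## 3. Absorbing errors in the potential

Throughout this section $|D^2K|$ and $|D^2h|$ are below a small absolute constant.

### 3.1. Away from critical points

**Lemma 3.1.** *Assume $v=\nabla h\ne0$, and let $y^\perp$ be the component of $y$ orthogonal to $v(x)$. Let $\psi(x,y)$ be smooth, with $\psi(x,v(x))=1$. Then $\mathcal S_{K+K'}[h]=0$ for*
$$K'=\tfrac12\,\nu(x)\,\psi(x,y)\,|y^\perp|^2,\qquad \nu=\mathfrak m\,\mathcal S_K[h].$$
*Here $\mathfrak m$ is a fixed smooth function of $D^2h$, $D^2K(x,v)$ and $v/|v|$.*

*Proof.* Let $\mathbf p$ be the projection onto $v^\perp$, so that $y^\perp=\mathbf p(y-v)$. For any $\nu$, on $\Gamma(h)$ we have
$$D_y^2K'=\nu\,\mathbf p,\qquad\sum_k\partial_{x_k}\partial_{y_k}K'=-\nu\operatorname{tr}(\mathbf p\,D^2h).$$
No derivative of $\nu$ appears, so (2.1) is an algebraic equation for $\nu$. When $D^2h$, $D^2K$ and $\nu$ vanish, its $\nu$-derivative is $-\frac12\operatorname{tr}\mathbf p=-1$. The implicit function theorem applies, and the solution vanishes where $\mathcal S_K[h]$ does. ∎

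We use two choices of $\psi$.

- **Type I:** $\psi=\chi(|y-v|/|v|)$. Then $K'$ is supported where $\frac12|v|\le|y|\le2|v|$.
- **Type II, at height $\kappa\ge4|v|$:** $\psi=|v|^{-2}\langle y,v\rangle\,\chi(|y|/\kappa)$. Then $K'$ is supported where $|y|\le\kappa/2$, and is $O(|y|^3)$.

Assume that $K$ has bounded derivatives and $\kappa\ge e^{-o(\Lambda)}$. Assume also that, for some numbers $\eta,\tau$,
$$h\prec_\Lambda\eta,\qquad|v|\ge e^{-o(\Lambda)}\eta,\qquad\mathcal S_K[h]\prec_\Lambda\tau\eta .\tag{3.1}$$
Then $v/|v|\prec_\Lambda1$ and $\nu/|v|\prec_\Lambda\tau$. So the type II correction is $\prec_\Lambda\tau$, however small $\eta$ is. If $\eta=1$, the same holds for the type I correction.

### 3.2. Along lines of critical points

**Lemma 3.2.** *Let $h_0$ be $\Lambda$-regular on a shell. Let $0<\eta\le1$ and $\tau=e^{-c\Lambda}$, with $c>0$ fixed. Let $h=\eta(h_0+e)$ with $e\prec_\Lambda\tau$. Suppose that $\mathcal S_0[h]\prec_\Lambda\eta\tau$, and that its support $E$ is at distance at least $e^{-o(\Lambda)}$ from the boundary of the shell.*

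*Then there is $u\prec_\Lambda\eta\tau$, supported in any prescribed $e^{-o(\Lambda)}$-neighborhood of $E$, such that:*

1. *$\nabla u=0$ at each point of a line where $\nabla h$ is parallel to that line;*
2. *the type II correction of $h+u$, with $K=0$ and $\kappa\ge e^{-o(\Lambda)}$, extends smoothly by zero over the critical points of $h+u$ and is $\prec_\Lambda\tau$;*
3. *if $\eta=1$, the same is true of the type I correction.*

*Proof.* Rotate so that one of the lines is parallel to the $x_3$-axis. Put $s_1=\partial_1h/\eta$ and $s_2=\partial_2h/\eta$. In a tube of radius $e^{-o(\Lambda)}$ about the line, $(s_1,s_2,x_3)$ are coordinates. This chart and its inverse are $\prec_\Lambda1$. The curve $\{s_1=s_2=0\}$ is within $e^{o(\Lambda)}\tau$ of the line.

We first find a formal series $\sum_{n\ge2}u_n(s_2,x_3)s_1^n$ that cancels the error to all orders in $s_1$. Suppose that the error left by the earlier terms is $O(s_1^{n-2})$. Adding $u_ns_1^n$ changes the Hessian by
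$$n(n-1)u_ns_1^{n-2}\,\nabla s_1\otimes\nabla s_1+O(s_1^{n-1}).$$
The determinant is affine in rank-one directions. So the coefficient of $s_1^{n-2}$ in the error changes by
$$n(n-1)u_n\,\big\langle(I-\operatorname{cof}H)\nabla s_1,\nabla s_1\big\rangle,$$
where $H$ is the Hessian before the change. Since $H$ is small, this determines $u_n$. Inductively, $u_n\prec_\Lambda\eta\tau$, and $u_n$ vanishes at the points of $\{s_1=0\}$ outside $E$.

As in Borel's lemma, multiply the $n$-th term by $\chi(s_1/t_n)$, where
$$t_n=c_n\big(1+\|u_n\|_{C^n}/(\eta\tau)\big)^{-1}.$$
For suitable absolute constants $c_n$, that term then has $C^{n-1}$ norm at most $2^{-n}\eta\tau$. For fixed $n$ we have $t_n\ge e^{-o(\Lambda)}$. Thus the sum is smooth and $\prec_\Lambda\eta\tau$. Multiply it by a cut-off in $(s_1,s_2)$ at a small scale $e^{-o(\Lambda)}$. Doing this for each line defines $u$. Since $u=O(s_1^2)$, claim 1 holds.

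Put $v=\nabla(h+u)$. In the tubes, $|v|\ge\frac12\eta|(s_1,s_2)|$. Away from them, $|v|\ge e^{-o(\Lambda)}\eta$ on the support of the error. The error $\mathcal S_0[h+u]$ is $\prec_\Lambda\eta\tau$ and vanishes to infinite order on the curves $\{s_1=s_2=0\}$. By Taylor's theorem,
$$\mathcal S_0[h+u]\prec_\Lambda\eta\tau\,(|v|/\eta)^k\qquad\text{for every }k .$$
Each derivative of $v/|v|$ or of $\eta/|v|$ costs at most a factor $e^{o(\Lambda)}\eta/|v|$. When $\eta=1$, the same is true of the type I cut-off. Claims 2 and 3 follow. ∎

## 4. Walls

### 4.1. Charges on one segment

Let $M$ be a large integer and $J=4M+7$. Let $\frac14=t_1<\dots<t_J=\frac12$ be equally spaced. We call $q\in\mathbb R^J$ *balanced* if $\sum_iq_it_i^k=0$ for all integers $|k|\le M$. Set
$$B_q(x)=\sum_i\frac{q_i}{|x-t_ie_3|}.$$

**Lemma 4.1.**

1. *If $q$ is balanced, and $|x|\le\frac18$ or $|x|\ge1$, then $|B_q(x)|\le C\|q\|_1\min\{4|x|,|x|^{-1}\}^M$.*
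2. *There is a balanced $q^0$ with alternating signs and $2\le|q_i^0|\le C^M$.*
3. *Suppose that $|x|\le1/c$ and that $x$ is at distance $s\ge c$ from the $x_3$-axis. Let $\xi$ be a unit vector in the plane through $x$ and the axis. Then some balanced $q$ with $\|q\|_1\le1$ satisfies $\xi\cdot\nabla B_q(x)\ge C(c)^{-M}$.*

*Proof.* In the Legendre expansions of $B_q$ at $0$ and at infinity, the first $M$ terms vanish. This gives claim 1.

For claim 2, take a multiple of $t_i^M/\prod_{k\ne i}(t_i-t_k)$. The divided difference on $J$ points annihilates polynomials of degree at most $J-2$, so this vector is balanced. The ratios of its entries are at most $C^M$.

For claim 3, put $A(\zeta)=\xi_3\zeta-\xi\cdot x$ and $D(\zeta)=(\zeta-x_3)^2+s^2$. Then $\xi\cdot\nabla B_q(x)=\sum q_ig(t_i)$ with $g=AD^{-3/2}$. By duality, the supremum of this sum over the admissible $q$ equals
$$\epsilon=\max_i|g(t_i)-\ell(t_i)|$$
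for some $\ell(\zeta)=\sum_{|k|\le M}\ell_k\zeta^k$. Moreover $\epsilon\le\max_i|g(t_i)|\le C$. The polynomial
$$F=\zeta^{2M}(A^2-\ell^2D^3)$$
has degree at most $J-1$ and satisfies $|F(t_i)|\le C\epsilon$. Lagrange interpolation gives $|F(\zeta_0)|\le C^M\epsilon$ at $\zeta_0=x_3+is$. But $D(\zeta_0)=0$ and $|A(\zeta_0)|=s$. So $|F(\zeta_0)|\ge s^{2M+2}$, and $\epsilon\ge C^{-M}$. ∎

### 4.2. A field that does not vanish on a sphere

Let $\Sigma=\Sigma_l$ be a marked sphere in a site with parameter $N$. Put
$$\lambda=\lambda_l,\qquad a=e^{-\lambda},\qquad M=\lceil60\lambda/\log N\rceil .$$
By (2.2),
$$\log M=o(N),\qquad N=o(M),\qquad M=o(\lambda).\tag{4.1}$$

We place copies of the segment $[\frac14,\frac12]$, scaled by a factor $\delta$, on the lines of the site.

- In the axial case, $\delta$ is the radius of $\Sigma$. We use $\delta[\frac14,\frac12]e_k$ for $k=1,2,3$.
- In the lattice case, $\delta$ is the lattice spacing. Take a maximal $100\delta$-separated subset of $\Sigma$. For each of its points $x$, place three segments in $B_{5\delta}(x+20\delta x/|x|)$, on three lattice lines that are not coplanar.

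The images of the points $t_i$ are the *nodes* of $\Sigma$. There are at most $e^{o(N)}$ of them. They are at distance at least $e^{-o(N)}$ from one another, from $\Sigma$, and from the boundary of the zone.

Each $x\in\Sigma$ is within $C\delta$ of two segments with the following properties. Their lines are at distance at least $c\delta$ from $x$, and the two planes through $x$ and these lines meet at an angle at least $c$. In the axial case, discard the axis on which $x$ has its largest coordinate in modulus. In the lattice case, project to the $(x_1,x_2)$-plane. Three nearby lines give a triangle of area at least $\delta^2/2$, so $x$ and two of its vertices span a triangle of area at least $\delta^2/6$.

**Proposition 4.2.** *Assign signs to the nodes of $\Sigma$, alternating along each segment. There is a function $W=\sum_pq_p|x-p|^{-1}$, summed over the nodes, whose charges have these signs and which satisfies:*

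1. *$1\le|q_p|\le e^{CM}$;*
2. *$|\nabla W|\ge e^{-CM}$ within distance $e^{-CM}$ of $\Sigma$;*
3. *$W\prec_\lambda a^3$ outside the zone of $\Sigma$.*

*Proof.* On each segment use the charges $\pm q^0+q'$, with the required sign. We choose the collection of all the $q'$ uniformly at random in the Euclidean unit ball of the direct sum of the spaces of balanced vectors. Claim 1 and the sign condition hold for every choice.

Claim 3 also holds for every choice. Indeed, Lemma 4.1(1) and interior estimates bound each derivative of $W$ outside the zone by $e^{o(\lambda)}N^{-M/20}$, and $N^{-M/20}\le a^3$.

Fix $x\in\Sigma$. Every unit vector has a projection of length at least $c$ onto one of the two planes above. By Lemma 4.1(3), the linear part of the map $q'\mapsto\nabla W(x)\in\mathbb R^3$ has all three singular values at least $e^{-CM}$. A three-dimensional marginal of the uniform measure on the unit ball of $\mathbb R^n$ has density at most $Cn^{3/2}$. Hence
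$$\mathbb P\big(|\nabla W(x)|\le2\epsilon\big)\le e^{CM}\epsilon^3 .$$
Near $\Sigma$ we have $|D^2W|\le e^{CM}$. So $|\nabla W|\ge\epsilon$ in an $e^{-CM}\epsilon$-neighborhood of $\Sigma$, provided that $|\nabla W|>2\epsilon$ on a net of $e^{CM}\epsilon^{-2}$ points. The probability that this fails is at most $e^{CM}\epsilon$. It is less than $1$ for $\epsilon=e^{-C'M}$ with $C'$ large. ∎

## 5. Realizing a charge by a neck

In this section $a=e^{-\lambda}$, and $d$ is a radius with
$$N=o(\log\tfrac1d),\qquad\log\tfrac1d=o(\lambda).$$
We write $\prec$ for $\prec_\lambda$, and $\lesssim$ for an inequality that holds up to a factor $e^{o(\lambda)}$.

**Proposition 5.1.** *Let $p\in\mathbb R^3$, and assume the following on a ball of radius $e^{-o(N)}$ about $p$.*

- *$K$ has uniformly bounded derivatives and vanishes to infinite order on $\{y=0\}$.*
- *$h\prec_N1$ has small Hessian, solves $\mathcal S_K[h]=0$, and satisfies $\nabla h(p)=0$.*
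- *The eigenvalues of $H=D^2h(p)$ have modulus at least $e^{-2N}$.*

*Let $\phi=q|x-p|^{-1}+\phi_0$, where $|q|=a^{1+o(1)}$, $q\det H>0$, and $\phi_0\prec a$ is harmonic in $B_{4d}(p)$.*

*Then there is a compact immersed $K$-special Lagrangian in $\mathbf B_{2d}(p)\cap\{|x-p|\le d\}$, of area at most $Cd^3$, whose boundary lies over $\{|x-p|=d\}$. Over $\{d/2\le|x-p|\le d\}$ it consists of two graphs $\Gamma(\phi+e_1)$ and $\Gamma(h+e_2)$, with*
$$e_1\prec a^{13/12},\qquad e_2\prec a .$$

### 5.1. Lawlor's necks

We use the following result; see [La] and [Ha, Theorem 7.78]. For $\alpha_1,\alpha_2,\alpha_3>0$, put
$$\Pi(s)=\frac{\prod_k(1+\alpha_ks^2)-1}{s^2},\qquad\psi_k(s)=\int_{-\infty}^s\frac{\alpha_k\,dt}{(1+\alpha_kt^2)\sqrt{\Pi(t)}} .$$
The map
$$\mathbb R\times S^2\ni(s,\omega)\mapsto\Big(e^{i\psi_k(s)}\sqrt{\alpha_k^{-1}+s^2}\;\omega_k\Big)_{k=1}^3\tag{5.1}$$
is a special Lagrangian embedding. Its ends are asymptotic to $\mathbb R^3$ and to $\operatorname{diag}(e^{i\theta_k})\mathbb R^3$, where $\theta_k=\psi_k(+\infty)$. Every triple of positive angles with sum $\pi$ arises in this way.

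Since $D^2K(p)=0$, the plane $\varpi_1=\{y=Hx\}$ is special for the Euclidean structure. So the arctangents of the eigenvalues of $H$ sum to zero. Suppose that $\det H<0$. Then exactly one of them is negative. Adding $\pi$ to it gives angles $\theta_k\ge\frac12e^{-2N}$ with sum $\pi$. In an eigenbasis of $H$, the corresponding neck is asymptotic to $\mathbb R^3\cup\varpi_1$.

By scaling we may assume $\min\alpha_k=1$. Since $\Pi\ge\max\alpha_k$, the angle belonging to the smallest parameter is at most $\pi(\max\alpha_k)^{-1/2}$. Therefore $\max\alpha_k\le e^{CN}$.

As $s\to-\infty$, uniformly in the parameters and with derivatives,
$$\psi_k(s)=\frac{1+O(s^{-2})}{3\sqrt{\alpha_1\alpha_2\alpha_3}\,|s|^3}.$$
Dilate the neck by the factor $\varrho$ defined by $\varrho^3=3\sqrt{\alpha_1\alpha_2\alpha_3}\,|q|$, and call the result $\mathcal N$. Thus $\varrho^3=a^{1+o(1)}$. Outside $\mathbf B_{C\varrho}$, the first end of $\mathcal N$ is the gradient graph of
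$$-|q|\,|x|^{-1}+O(|q|\varrho^2|x|^{-3}).\tag{5.2}$$
By the symmetry $s\mapsto-s$, the second end is a graph over $\varpi_1$ with the same decay. If $\det H>0$, we use the complex conjugate of the neck for $-H$, which reverses the sign in (5.2). In both cases the leading term is $q/|x|$.

For bounded $s$, both $\psi_k'$ and $(\alpha_k^{-1}+s^2)^{1/2}$ are at least $e^{-CN}$. So (5.1) is an immersion whose differential is bounded below by $e^{-CN}$, with derivatives bounded above by powers of $e^N$. Put $w=(\varrho^2+|z|^2)^{1/2}$. It follows that $\mathcal N$ has bounded geometry at scale $w$, with constants $e^{C_kN}$ at order $k$.

Let $\|u\|_{k,\gamma}$ be the $C^{k,1/2}$ norm on $\mathcal N$ in which $u$ is weighted by $w^\gamma$ and each derivative by a further factor $w$. Since $\mathcal N$ is minimal,
$$\Delta w^{-\gamma}=-\gamma w^{-\gamma-2}\Big(3-(\gamma+2)\frac{|z^\top|^2}{w^2}\Big)\le-\gamma(1-\gamma)w^{-\gamma-2}\qquad(0<\gamma<1).\tag{5.3}$$
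This barrier, an exhaustion and the Schauder estimates give a right inverse of $\Delta$ with
$$\|\Delta^{-1}F\|_{k+2,1/2}\le e^{C_kN}\|F\|_{k,5/2}.\tag{5.4}$$

### 5.2. Proof of Proposition 5.1

*Step 1: straightening the two sheets.* Extend $\phi_0$ by a cut-off, keeping it unchanged on $B_{7d/2}(p)$. By the inverse function theorem, near $p$,
$$\Gamma(h-\phi_0)=\{x=p+H^{-1}y+\nabla G(y)\}.$$
Here $G$ is defined for $|y|\le e^{-CN}$, with $|D^kG|\le e^{C_kN}$ and $|\nabla G(0)|+|D^2G(0)|\lesssim a$. The map
$$\Xi(x,y)=\big(x',\,y+\nabla\phi_0(x')\big),\qquad x'=p+x+\nabla G(y),$$
is symplectic on $\mathbf B_{3d}$. It sends $\varpi_1$ to $\Gamma(h)$, and it sends $\{y=y_0\}$ to $\Gamma(\phi_0+y_0\cdot x)$.

For a Lagrangian plane $\varpi$ at $z$, let $\vartheta_0(\varpi)$ be the argument of $\Omega_0$ on $\varpi$, modulo $\pi$. Write the argument of $\Xi^*\Omega_K$ on $\varpi$ as $\vartheta_0(\varpi)+\vartheta_1(z,\varpi)$. The derivatives of $\vartheta_1$ of order $k$ are at most $e^{C_kN}$. In addition:

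(i) $\vartheta_1\prec a$ on $\{y=0\}$, as a function of $(x,\varpi)$. Indeed, $D\Xi-I\prec a$ there.

(ii) $|\vartheta_1(z,\mathbb R^3)|\lesssim(a+|y|)^2$. Indeed, $\phi_0+y_0\cdot x$ is harmonic and $K$ vanishes to infinite order on $\{y=0\}$. Together with (i), this gives
$$|\vartheta_1(z,\varpi)|\lesssim(a+|y|)\big(a+|y|+|\varpi-\mathbb R^3|\big).$$

(iii) $\vartheta_1(z,\varpi_1)=0$ for $z\in\varpi_1$, since $\Gamma(h)$ is $K$-special.

*Step 2: solving the equation.* Let $A$ be the second fundamental form of $\mathcal N$. Given a function $u$ with $|A||\nabla u|$ small, define a tangent field $V$ by the pointwise equation
$$V^\flat+\tfrac12\langle V,iA(V,\cdot)\rangle=du .$$
Let $\mathcal N_u$ be the image of $z\mapsto z+iV$. This map pulls back the Liouville form $\frac12\langle iz,dz\rangle$ to
$$\tfrac12\langle iz,dz\rangle+\tfrac12d\langle z,V\rangle-du .$$
Hence $\mathcal N_u$ is Lagrangian. By the first variation of the phase, its Euclidean phase is $\Delta u+\mathcal R(u)$. The remainder $\mathcal R$ vanishes to second order in $(\nabla u/w,\nabla^2u)$, and its coefficients are controlled by the geometry of $\mathcal N$.

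Let $\chi_d$ be a cut-off at scale $d$, equal to $1$ on $\mathbf B_{5d/2}$ and supported in $\mathbf B_{11d/4}$. We solve
$$u=-\Delta^{-1}\big[\chi_d\,\big(\mathcal R(u)+\vartheta_1(\mathcal N_u)\big)\big].\tag{5.5}$$

At $u=0$ we have $|\vartheta_1(\mathcal N)|\lesssim\varrho^3w^{-2}$, and the same bound holds for its weighted derivatives. In the core and on the first end this follows from (i). On the second end it follows from (iii). There the distance from $\varpi_1$ is $\lesssim\varrho^3w^{-2}$, the tilt is $\lesssim\varrho^3w^{-3}$, and $|\partial_\varpi\vartheta_1|\lesssim w$ by (i). Thus
$$\|\chi_d\vartheta_1(\mathcal N)\|_{k,5/2}\lesssim\varrho^3 .$$

Consider the ball $\|u\|_{k+2,1/2}\le\varrho^{2.9}$. On it, $\chi_d\mathcal R$ has Lipschitz constant $\lesssim\varrho^{0.4}$ for the norms in (5.4). By (i) and $w\le Cd$, the Lipschitz constant of $\chi_d\vartheta_1(\mathcal N_u)$ is at most $e^{C_kN}(d+a^{1/2})$. Since $N=o(\log\frac1d)$, the right side of (5.5) is a contraction.

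The fixed points for different $k$ coincide, and they are smooth by elliptic regularity. They satisfy $\|u\|_{k+2,1/2}\lesssim\varrho^3$. So $\Xi(\mathcal N_u\cap\mathbf B_{2d})$ is immersed and $K$-special.

*Step 3: the charge is almost unchanged.* On the first end, $\mathcal N_u$ has height $\lesssim\varrho^3w^{-2}$ and tilt $\lesssim\varrho^3w^{-3}$. By (ii) and the bound on $u$, equation (5.5) gives there
$$|\Delta u|\lesssim\varrho^6w^{-5}\le\varrho^{15/4}w^{-11/4}.$$
On the boundary of that end, $w$ is comparable to $\varrho$, so $|u|\lesssim\varrho^{13/4}w^{-3/4}$. Also $u\to0$ at infinity. The barrier (5.3) with $\gamma=3/4$ extends this bound to the whole end.

Where $w$ is comparable to $d$, the same computation gives $\Delta u\prec a^2$ on the first end. Interior estimates then give $u\prec a^{13/12}$ there.

On this part of the first end, $\Xi$ translates by $p$, adds $\nabla\phi_0$, and displaces $x$ by a further amount $\prec a$. That displacement changes the graph by an amount $\prec a^2$. By (5.2), the image is the graph of a closed form that differs from $d\phi$ by $\prec a^{13/12}$. On the second end, the image differs from $\Xi(\varpi_1)=\Gamma(h)$ by $\prec a$. The annulus is simply connected, so both forms have potentials.

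Keep the part lying over $\{|x-p|\le d\}$. The area bound follows from the monotonicity formula for $\mathcal N$, which has density $2$ at infinity. ∎

## 6. Proof of Proposition 2.4

For each marked sphere $\Sigma_l$, take $a_l$, $M_l$ and the nodes from Section 4.2, and set
$$d_l=\exp\big(-\sqrt{M_l\lambda_l}\big).$$
Then $a_{l+1}=a_l^2$ and $M_l\ll\log(1/d_l)\ll\lambda_l$. We write $\prec$ for $\prec_{\lambda_l}$, which is the same relation as $\prec_{\lambda_{l\pm1}}$.

### 6.1. Preparing the carriers

Fix a site. On each of its lines, with arclength parameter $t$, choose $f\prec_N1$ that vanishes exactly at the nodes of all the marked spheres of the site. We also require
$$|f|\ge e^{-o(N)}\min\{1,\operatorname{dist}(\cdot,\text{nodes})\}.$$
This is possible because the nodes are $e^{-o(N)}$-separated. Let $F'=f$.

Add to the carrier the function $e^{-N}F(t)$ near each line. Cut it off in the normal directions and in $Z^+\setminus Z$, both at scale $e^{-o(N)}$. Then apply Lemma 3.2 with $\eta=1$ and $\tau=e^{-N}$, and add the type I correction to $K$. By (b) and (c), this affects no other sheet.

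The corrections are $\prec_Ne^{-N}$, so they tend to zero in $C^\infty$. Summing over the sites gives a new configuration. We keep the names $K$ and $h$.

On the lines within $Z$, the vector $\nabla h$ is tangent to the line, with component $e^{-N}f$. Consequently:

- $|\nabla h|\ge e^{-2N}\min\{1,\operatorname{dist}(\cdot,\text{nodes})\}$ in $Z$;
- at each node, the eigenvalues of $D^2h$ have modulus at least $e^{-2N}$;
- the sign of $\det D^2h$ at the nodes alternates along each segment;
- over $Z^+$, $K$ vanishes for $|y|<\frac12|\nabla h|$, and it vanishes to infinite order on $\{y=0\}$.

In particular, for each sphere $\Sigma_l$ of the site:

> $(*)$ Over the points of $Z$ at distance at least $d_l/2$ from the nodes, we have $|\nabla h|\ge4d_l^2$. There the slab $\{|y|\le d_l^2\}$ meets $L$ only in $\mathbb R^3$, and $K=0$ in it.

Apply Proposition 4.2 with the signs of $\det D^2h$. Let $W_l$ be $a_l$ times the resulting function. Then $W_l\prec a_l^4$ outside the zone of $\Sigma_l$.

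### 6.2. The new sheet between two walls

If $\Sigma_l$ and $\Sigma_{l+1}$ lie in different sites, put $P_l=0$. Otherwise, let $R'$ be the inner radius of $Z'_l$ and let $\delta'=\lambda_l^{-1/5}R'$. Put
$$P_l=a_l^{5/2}\operatorname{Re}\int_0^{x_1+ix_2}\prod_{\omega\in\delta'\mathbb Z^2,\ |\omega|\le10R'}\frac{\zeta-\omega}{R'}\,d\zeta .$$
The product has $O(\lambda_l^{2/5})$ factors. Hence $a_l^{-5/2}P_l$ is $\lambda_l$-regular on the site containing $\Sigma_l$. Since $P_l$ is harmonic and independent of $x_3$, it solves $\mathcal S_0[P_l]=0$.

Let $V_l=W_l+W_{l+1}+P_l$. The *band* of $\Sigma_l$ is its $d_l$-neighborhood. For a node $p$, we write $d$ and $a$ for the values attached to its sphere.

Choose a cut-off $\chi_l\prec1$ as follows. It equals $1$ between $\Sigma_l$ and $\Sigma_{l+1}$ and on their bands, except in the balls $B_{5d}(p)$. It vanishes in the balls $B_{4d}(p)$, and beyond twice the width of the two bands. On its support, $V_l$ is harmonic and $V_l\prec a_l$.

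Since $K=O(|y|^3)$,
$$\mathcal S_K[\phi]=\Delta\phi+b\cdot\nabla\phi+O\big(|\nabla\phi|^2+|D^2\phi|^2\big),\qquad b=-\tfrac12\nabla_y\Delta_yK(x,0).$$
Over the sites, $b=0$ and the remainder is cubic. If the support of $\chi_l$ leaves a site, then $P_l=0$, and $V_l\prec a_l^4$ outside the two zones. In either case,
$$\chi_l\,\mathcal S_K[V_l]\prec a_l^3 .$$
Also $\chi_lb\to0$ in $C^\infty$. Indeed, $b$ vanishes to infinite order at $0$, and $\chi_l$ varies only inside the sites.

Let $\mathcal G$ be the Newtonian potential, normalized by $\Delta\mathcal G=\mathrm{id}$. The estimates above show that, for each $k$, the map
$$u\mapsto-\mathcal G\big[\chi_l\,(\mathcal S_K[V_l+u]-\Delta u)\big]$$
is a contraction of the ball of radius $a_l^2$ in $C^{k+2,1/2}(B_1)$. Its fixed point $u_l$ is smooth and satisfies $u_l\prec a_l^3$. The function $\phi_l=V_l+u_l$ solves $\mathcal S_K[\phi_l]=0$ where $\chi_l=1$. In the balls $B_{4d}(p)$ it is harmonic except for its pole.

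Define $\phi=\phi_l$ between $\Sigma_l$ and $\Sigma_{l+1}$, interpolating between $\phi_{l-1}$ and $\phi_l$ with a cut-off inside the band of $\Sigma_l$. In the zone of $\Sigma_l$, the terms $W_{l-1}$, $P_{l-1}$ and $u_{l-1}$ are $\prec a_l^2$, $\prec a_l^{5/4}$ and $\prec a_l^{3/2}$ respectively. The terms $W_{l+1}$, $P_l$ and $u_l$ are smaller. Thus
$$\phi-W_l\prec a_l^{5/4}\quad\text{in the zone of }\Sigma_l,\qquad\phi-P_l\prec a_l^3\quad\text{in the gap after it, if there is one}.\tag{6.1}$$

### 6.3. Removing the errors

We now add $\Gamma(\phi)$ to $L$ and modify it in three kinds of regions. These regions are pairwise disjoint.

*The bands.* By Proposition 4.2 and (6.1), on the band of $\Sigma_l$ we have
$$\phi\prec a_l,\qquad|\nabla\phi|\ge e^{-o(\lambda_l)}a_l,\qquad\mathcal S_K[\phi]\prec a_l^{5/4}.$$
So (3.1) holds with $\eta=a_l$ and $\tau=a_l^{1/4}$. Add the type II correction at height $d_l^2$. By $(*)$, it disturbs no other sheet.

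*The gaps.* Use a cut-off supported in the gap to replace $\phi$ by $P_l$ on a neighborhood of $Z_l'^+$. By $(*)$, $K=0$ near this part of the graph. By (6.1), Lemma 3.2 applies with $\eta=a_l^{5/2}$ and $\tau=a_l^{1/2}$. Perform the modification it provides, and add the type II correction at height $d_l^2$. Both are supported away from $Z_l'^+$, and no other sheet is disturbed.

*The nodes.* At a node $p$, the carrier $h$ and the function $\phi$ satisfy the hypotheses of Proposition 5.1. Over $\{|x-p|\le d\}$, replace their two graphs by the neck. Cut off $e_1$ and $e_2$ in $\{d/2<|x-p|<d\}$, so that the neck joins the two sheets smoothly. The remaining errors are supported over $\{d/2\le|x-p|\le5d\}$.

In this annulus the pole at $p$ dominates the rest of $\phi$, because $d^{-2}\gg e^{CM}$. So the end joined to $\Gamma(\phi)$ satisfies (3.1) with $\eta=a$ and $\tau=a^{1/12}$. We correct it by type II at height $d^2$. The end joined to the carrier satisfies (3.1) with $\eta=1$ and $\tau=a$. We correct it by type I.

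The first correction is supported in $\{|y|\le d^2/2\}$. By $(*)$ and (c), the second is supported in $\{d^2<|y|<\kappa\}$. Thus each of them changes the equation of only the intended sheet.

### 6.4. Conclusion

Every correction in Section 6.3 is $O(|y|^3)$ and $\prec a_l^{1/12}$. So these corrections tend to zero in $C^\infty$. Their supports are disjoint and accumulate only at $0$. The new potential is therefore smooth, is $O(|y|^3)$, and vanishes to infinite order at $0$. In a small punctured ball, the new Lagrangian is properly immersed and special for this potential, and $\mathbb R^3$ is still one of its components.

The necks attached at $\Sigma_l$ have total area at most $d_l^2$. By (2.2) and (a), those meeting $\mathbf B_r$ have total area $o(r^3)$. Outside the necks, we changed the carriers by amounts tending to zero in $C^2$, and we added one graph. That graph has $|\nabla\phi|=o(|x|)$ and $|D^2\phi|\to0$ as $x\to0$. Hence the new configuration has multiplicity $Q+1$.

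Finally, consider $Z_l'^+\times\{|y|\le d_l^2\}$. There the potential vanishes, and the Lagrangian consists of $\mathbb R^3$ and $\Gamma(P_l)$. Since $\log(1/a_l)=o(\lambda_l^2)$, the function $P_l$ is $\lambda_l^2$-regular. Its lines form the lattice of spacing $(\lambda_l^2)^{-1/10}R'$. So the shells $Z'_l$ are lattice sites, with carriers $P_l$, heights $d_l^2$ and parameters $\lambda_l^2$. ∎
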